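\documentclass{amsart}

\usepackage{amssymb}
\usepackage{enumerate}
\usepackage{algorithm}
\usepackage{algorithmic}

\newtheorem{definition}{Definition}
\newtheorem{lem}{Lemma}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem*{question}{Question}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Pol}{\mathcal{P}}
\newcommand{\mm}{\mathfrak{m}}

\begin{document}

\title{Realizing Isolated Singularities by Polynomials of Low Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Given a holomorphic function of $n$ variables with an isolated critical point of Milnor number $\mu$, we show that a local change of coordinates turns it into a polynomial of degree less than $(n+5)\mu^{1/n}$. Furthermore, any finite list of isolated hypersurface singularities with total Milnor number $\mu$ is the complete list of singularities of a hypersurface in $\PP^n$ of degree less than $(n+5)\mu^{1/n}$. This answers a question of Greuel, Lossen and Shustin, for which the case $n=2$ was known. The exponent $1/n$ is optimal, and we determine the best constant up to a factor that tends to $2$ as $n$ grows. The proofs rest on a sharp interpolation theorem for finite schemes in general coordinates, obtained by reducing a Borel-fixed ideal to one variable.
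\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $\OO=\CC\{X_1,\ldots,X_n\}$, $n\geq2$, be the ring of holomorphic germs at the origin, with maximal ideal $\mm$. Consider a germ $f\in\OO$ with an isolated critical point at the origin. Its Jacobian ideal and its Milnor number are
\[
J_f=\left(\frac{\partial f}{\partial X_1},\ldots,\frac{\partial f}{\partial X_n}\right),\qquad \mu=\dim\OO/J_f,
\]
so $\mu$ is the multiplicity of the origin as a zero of the gradient system. We use two equivalence relations.
\begin{enumerate}
\item Germs $f$ and $g$ are \emph{right equivalent} if $g=f\circ\chi$ for a biholomorphic germ $\chi$.
\item Germs $f,g\in\mm$ define singularities of the same \emph{analytic type} if the germs $\{f=0\}$ and $\{g=0\}$ are isomorphic, that is, if $g=u\cdot(f\circ\chi)$ for such a $\chi$ and a unit $u$.
\end{enumerate}

By the finite determinacy theorem \cite{Tou68,GLS07}, $f$ is right equivalent to its Taylor polynomial of degree $\mu+1$. By B\'ezout's theorem, an isolated critical point of a polynomial of degree $d$ has $\mu\leq(d-1)^n$. Hence the least degree $d(f)$ of a polynomial right equivalent to $f$ satisfies
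\begin{equation}\label{classical}
\mu^{1/n}+1\leq d(f)\leq\mu+1.
\end{equation}

For $n=2$, Shustin \cite{Shu04} showed that the lower bound has the right order:
\begin{equation}\label{shustin}
d(f)\leq a\sqrt{\mu}
\end{equation}
with an absolute constant $a$. He proved a bound of the same form for the degree of a plane curve with a singular point of given analytic type. In \cite[Section 7.2]{GLS06}, Greuel, Lossen and Shustin asked for the analogue in all dimensions.

\begin{question}
Is there a constant $A(n)$ such that every analytic type of isolated hypersurface singularity, with Milnor number $\mu$, occurs on a hypersurface in $\PP^n$ that has only isolated singularities and has degree
\begin{equation}\label{glsquestion}
d\leq A(n)\,\mu^{1/n}\,?
\end{equation}
\end{question}

For $n\geq3$, bounds of this order were obtained for singularities of corank at most two and for quasihomogeneous singularities \cite{SW04}. For arbitrary singularities in three or more variables, we know of no earlier bound that is sublinear in $\mu$.

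\vskip 10pt
\paragraph*{\bf Our Contributions}

We answer the question affirmatively for every $n$.

One step of the proof resembles a substitution used by Hao, Jiang, Li and Zhi \cite[Section 3]{HJLZ17} at a zero whose Jacobian matrix has corank one. They take $X_1$ along the kernel and solve the $n-1$ regular equations for $X_2,\ldots,X_n$. Each of these variables can then be traded for terms of order at least two, and repeating the trade reduces the multiplicity to a statement about pure powers of $X_1$. At a zero of higher corank there are not enough regular equations to do this. In our proof the substitution $X_i\mapsto X_1^2$ arises in another way, as a symmetry of a limit of the ideal under changes of coordinates. It gives $X_1$ the weight $1$ and the other variables the weight $2$, and leads to the counting function
\begin{equation}\label{nudef}
\nu_n(D)=\#\{\alpha\in\NN^n:\ \alpha_1+2(\alpha_2+\cdots+\alpha_n)\leq D\}.
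\end{equation}

Firstly, in Theorem \ref{thmfinite}, we show that a finite scheme of length $\ell$ and embedding dimension at most $n$, embedded in $\CC^n$ in a general way, imposes independent conditions on polynomials of degree at most $d$ as soon as
\begin{equation}\label{maincondition}
\ell<\nu_n(d+1).
\end{equation}
By Theorem \ref{thmsharp}, this condition is best possible for all $n\geq2$ and $d\geq1$.

Secondly, in Theorem \ref{thmcritical}, we replace the upper bound in (\ref{classical}) by
\begin{equation}\label{newbound}
d(f)<\left(2^{n-1}(n+1)!\left(\mu+\frac n2\right)\right)^{1/n}-1.
\end{equation}
Theorem \ref{thmsystem} gives a similar bound for an isolated zero of a square system, of any corank.

Thirdly, in Theorem \ref{thmvariety} and Corollary \ref{corprojective}, we prescribe several singularities at once. Given analytic types with Milnor numbers $\mu_1,\ldots,\mu_r$, there is a hypersurface of degree $d$ in $\PP^n$ with these singularities and no others whenever
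\begin{equation}\label{sufficient}
\mu_1+\cdots+\mu_r\leq\frac{(d+1)^n}{2^{n-2}(n+2)!}.
\end{equation}
The condition $\mu_1+\cdots+\mu_r\leq(d-1)^n$ is necessary, so (\ref{sufficient}) has the right order in $d$. In particular, (\ref{glsquestion}) holds with $A(n)=n+5$.

Finally, in Theorem \ref{thmlower}, we show that the constant has to grow linearly with $n$. The least constant $A^*(n)$ in (\ref{glsquestion}) satisfies
\begin{equation}\label{twosided}
\big((n-1)!\big)^{1/n}\leq A^*(n)\leq\big(2^{n-2}(n+2)!\big)^{1/n}.
\end{equation}
The two sides are asymptotic to $n/e$ and $2n/e$. We do not determine $A^*(n)$ exactly.

\vskip 10pt
\paragraph*{\bf Related Works}

Greuel, Lossen and Shustin \cite{GLS98} obtained the first bound of order $\sqrt\mu$ for plane curve singularities prescribed up to topological type. Shustin \cite{Shu04} treated analytic types and critical points in two variables. We follow the strategy of these papers, which is to encode the singularity by a finite scheme and to prove that the scheme imposes independent conditions in general position. Their proofs of independence use the geometry of curves on a surface, and it is this step that we replace. Shustin and Westenberger \cite{SW04} used patchworking to treat the classes mentioned above in all dimensions.

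For special types, explicit constructions give better constants than ours. The case of corank one, that is, of $A_k$ singularities, is discussed by Gusein-Zade and Nekhoroshev \cite{GZN99} and by Koll\'ar \cite{Kol99}. Alexander and Hirschowitz \cite{AH00} proved that general unions of multiple points have maximal rank in large degree when the multiplicities are bounded. In the present problem a single point may carry the whole length.

Degeneration to an ideal fixed by a Borel subgroup of the \emph{linear} group is a classical tool, going back to Hartshorne \cite{Har66} and Galligo \cite{Gal74}. We apply it to a Borel subgroup of the group of jets of \emph{nonlinear} coordinate changes, whose fixed ideals are much more constrained. The determinacy lemma is due to Tougeron \cite{Tou68}, and the inequality between the Milnor and Tjurina numbers in Section \ref{seclower} is due to Liu \cite{Liu18}. We include their short proofs.

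\vskip 10pt
\paragraph*{\bf Structure of the Paper}

Section \ref{secprelim} introduces the spanning degree of a finite algebra and collects three elementary lemmas. In Section \ref{secspan}, we bound the spanning degree, first for local algebras and then in general, and we show that the bound is attained. In Section \ref{secmodels}, we construct polynomial systems, polynomials and hypersurfaces with prescribed singularities, and we prove the lower bound in (\ref{twosided}).

\section{Preliminaries}\label{secprelim}

\subsection{Spanning Degree}

Let $\Pol_d$ be the space of polynomials of degree at most $d$ in $X_1,\ldots,X_n$. By a \emph{finite algebra} we mean a product
\begin{equation}\label{product}
A=\OO/I_1\times\cdots\times\OO/I_r,
\end{equation}
where $r\geq1$ and the $I_j$ are proper ideals of finite colength. These are the coordinate rings of the nonempty finite schemes of embedding dimension at most $n$.

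\begin{definition}
For $a=(a_1,\ldots,a_n)\in A^n$, let $\delta(a)$ be the least $d$ such that the monomials $a^\alpha$, $|\alpha|\leq d$, span $A$ over $\CC$. We put $\delta(a)=\infty$ if there is no such $d$. The \emph{spanning degree} of $A$ is
\[
\delta(A)=\min_{a\in A^n}\delta(a).
\]
\end{definition}

The condition $\delta(a)\leq d$ says that a matrix whose entries are polynomials in the coordinates of $a$ has rank $\dim A$. It is therefore Zariski open in the affine space $A^n$. If it holds for one tuple, it holds for a general tuple.

The spanning degree is always finite. Indeed, choose distinct points $p_1,\ldots,p_r\in\CC^n$ and let $a$ have the component $p_j+(X_1,\ldots,X_n)$ in $\OO/I_j$. Then $a$ generates $A$ by the Chinese remainder theorem.

\begin{lem}\label{lemlift}
Suppose that all ideals $I_j$ in (\ref{product}) lie in $\mm^2$, and that $\delta(a)\leq d$. Let $\psi_j\in\OO^n$ represent the $j$-th component of $a$, and put $p_j=\psi_j(0)$. Then the points $p_j$ are distinct, and each $\psi_j:(\CC^n,0)\to(\CC^n,p_j)$ is biholomorphic. Moreover, for any $h_1,\ldots,h_r\in\OO$ there is $P\in\Pol_d$ with
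\[
P\circ\psi_j-h_j\in I_j,\qquad j=1,\ldots,r.
\]
\end{lem}

\begin{proof}
The last assertion restates $\delta(a)\leq d$. Taking $h_j=1$ and $h_i=0$ for $i\neq j$ gives a polynomial with value $1$ at $p_j$ and value $0$ at the other $p_i$, so the points are distinct. Since $I_j\subset\mm^2$, the components of $\psi_j$ generate the algebra $\OO/\mm^2$. Their linear parts therefore span $\mm/\mm^2$, and $\psi_j$ is biholomorphic.
\end{proof}

\subsection{Weighted Monomials}

We call
\[
w(\alpha)=\alpha_1+2(\alpha_2+\cdots+\alpha_n)
\]
the \emph{weight} of $X^\alpha$. Thus $\nu_n(D)$ counts the monomials of weight at most $D$.

\begin{lem}\label{lemcount}
For every integer $D\geq0$,
\[
\nu_n(D)>\frac{(D+1)^n}{2^{n-1}n!}.
\]
\end{lem}

\begin{proof}
The right side is the volume of the simplex $\{y\in\mathbb{R}_{\geq0}^n:w(y)<D+1\}$. Rounding a point of this simplex down gives some $\alpha\in\NN^n$ with $w(\alpha)\leq D$. Hence the simplex is covered by the $\nu_n(D)$ unit cubes $\alpha+[0,1)^n$ with $w(\alpha)\leq D$. Since $n\geq2$, the cube at $(D,0,\ldots,0)$ has a part of positive volume outside the simplex.
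\end{proof}

\subsection{Finite Determinacy}

The following lemma provides an ideal that determines $f$ and whose colength is linear in $\mu$.

\begin{lem}\label{lemtougeron}
Let $f\in\OO$ have an isolated critical point at the origin, with Milnor number $\mu$. Then
\begin{equation}\label{colength}
\dim\OO/\mm J_f^2\leq(n+1)\left(\mu+\frac n2\right).
\end{equation}
If $g-f\in\mm J_f^2$, then $g$ is right equivalent to $f$ and $J_g=J_f$.
\end{lem}

\begin{proof}
The $\OO/J_f$-module $J_f/J_f^2$ has $n$ generators, so its dimension is at most $n\mu$. The vector space $J_f^2/\mm J_f^2$ has $n(n+1)/2$ generators. Adding $\dim\OO/J_f=\mu$ gives (\ref{colength}).

Write $\partial_i=\partial/\partial X_i$ and $g-f=\sum_{i,j}c_{ij}\,\partial_if\,\partial_jf$ with $c_{ij}\in\mm$. By Taylor's formula there are holomorphic germs $q_{kl}$ such that
\[
f(X+U)=f(X)+\sum_kU_k\,\partial_kf(X)+\sum_{k,l}U_kU_l\,q_{kl}(X,U).
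\]
Substitute $U_k=\sum_iY_{ki}\,\partial_if$, with new variables $Y_{ki}$. We obtain
\[
f(X+U)-f(X)=\sum_{i,j}\Big(Y_{ij}+\sum_{k,l}Y_{ki}Y_{lj}\,q_{kl}(X,U)\Big)\partial_if\,\partial_jf.
\]
Consider the $n^2$ equations
\[
Y_{ij}+\sum_{k,l}Y_{ki}Y_{lj}\,q_{kl}(X,U)=c_{ij}(X).
\]
They hold at $(X,Y)=(0,0)$, and their Jacobian matrix with respect to $Y$ is the identity there. The implicit function theorem gives a solution with all $Y_{ij}\in\mm$. Then $U_k\in\mm J_f\subset\mm^2$, so $\chi=X+U$ is biholomorphic, and $g=f\circ\chi$.

Finally, $\partial_i(g-f)\in J_f^2+\mm J_f=\mm J_f$. Hence $J_g=J_f$ by Nakayama's lemma.
\end{proof}

\section{Spanning Degree of Finite Algebras}\label{secspan}

We first treat an algebra supported at one point. The general case then follows by letting the points collide.

\subsection{Local Algebras}

Let $I\subset\OO$ be an ideal of finite colength $\ell\geq1$. Fix $N\geq\max(\ell,2)$. Then $\mm^N\subset I$, and we identify the ideals of $\OO$ containing $\mm^N$ with the ideals of $R=\OO/\mm^N$.

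Let $B$ be the group of algebra automorphisms $\sigma$ of $R$ with triangular linear part:
\begin{equation}\label{borelgroup}
\sigma(X_i)\in\CC X_i+\cdots+\CC X_n+\mm^2,\qquad i=1,\ldots,n.
\end{equation}
It is a linear algebraic group. An element of $B$ is given by the images $\sigma(X_i)$, which are arbitrary subject to (\ref{borelgroup}) and to the coefficient of $X_i$ in $\sigma(X_i)$ being nonzero. As a variety, $B$ is thus the product of $(\CC^*)^n$ and an affine space, so it is connected. Taking linear parts maps $B$ to the group of triangular matrices. The kernel acts trivially on each $\mm^k/\mm^{k+1}$, so it is unipotent. Hence $B$ is solvable.

The next lemma is the reduction to one variable.

\begin{lem}\label{lemreduction}
Let $I_0\supset\mm^N$ be an ideal fixed by $B$. Then $I_0$ is a monomial ideal, and the following hold.
\begin{enumerate}[(1)]
\item If $X^\alpha\in I_0$, then $X_1^{w(\alpha)}\in I_0$.
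\item If $X_1^k\in I_0$, then $\mm^k\subset I_0$.
\item If $\dim\OO/I_0<\nu_n(d+1)$, then $\mm^{d+1}\subset I_0$.
\end{enumerate}
\end{lem}

\begin{proof}
The group $B$ contains the diagonal torus. The monomials of degree less than $N$ form a basis of $R$ consisting of eigenvectors with distinct characters. So $I_0/\mm^N$ is spanned by monomials. Consequently, every monomial that occurs in an element of $I_0$ belongs to $I_0$.

(1) The substitution
\[
X_1\mapsto X_1,\qquad X_i\mapsto X_i+X_1^2\quad(2\leq i\leq n)
\]
defines an element of $B$. If $X^\alpha\in I_0$, then
\[
X_1^{\alpha_1}\prod_{i=2}^n(X_i+X_1^2)^{\alpha_i}\in I_0.
\]
The monomial $X_1^{w(\alpha)}$ occurs in this product with coefficient $1$.

(2) The substitution that sends $X_1$ to $X_1+\cdots+X_n$ and fixes the other variables also defines an element of $B$. Hence $(X_1+\cdots+X_n)^k\in I_0$. Every monomial of degree $k$ occurs in this power.

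(3) There are $\nu_n(d+1)$ monomials of weight at most $d+1$. They cannot be linearly independent modulo $I_0$, so one of them, say $X^\alpha$, lies in the monomial ideal $I_0$. By (1), $X_1^{w(\alpha)}\in I_0$, and hence $X_1^{d+1}\in I_0$. By (2), $\mm^{d+1}\subset I_0$.
\end{proof}

We use Borel's fixed point theorem \cite[Theorem 10.4]{Bor91}: a connected solvable linear algebraic group acting algebraically on a nonempty projective variety has a fixed point.

\begin{thm}\label{thmlocal}
Let $I\subset\OO$ be an ideal of colength $\ell$, where $1\leq\ell<\nu_n(d+1)$. Then $\delta(\OO/I)\leq d$.
\end{thm}

\begin{proof}
Let $\mathcal G$ be the Grassmannian of subspaces of codimension $\ell$ in $R$. The group $B$ acts on $\mathcal G$. Let $Y\subset\mathcal G$ be the Zariski closure of the orbit of $I$. It is a nonempty projective variety, stable under $B$. Being stable under multiplication by each $X_i$ is a closed condition on a subspace, so every point of $Y$ is an ideal.

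By Borel's theorem, $Y$ contains an ideal $I_0$ fixed by $B$. Its colength is $\ell$. By Lemma \ref{lemreduction}(3), $\mm^{d+1}\subset I_0$, and therefore $\Pol_d\to R/I_0$ is surjective.

The subspaces $I'\in\mathcal G$ for which $\Pol_d\to R/I'$ is surjective form a Zariski open set. This set meets the closure of the orbit of $I$, so it meets the orbit itself. Thus $\Pol_d\to R/\sigma(I)$ is surjective for some $\sigma\in B$. Applying $\sigma^{-1}$, we see that the monomials of degree at most $d$ in
\[
a_i=\sigma^{-1}(X_i),\qquad i=1,\ldots,n,
\]
span $R/I=\OO/I$.
\end{proof}

\subsection{Arbitrary Finite Algebras}

\begin{thm}\label{thmfinite}
Let $A$ be a finite algebra of dimension $\ell$. If
\[
\ell<\nu_n(d+1),
\]
then $\delta(a)\leq d$ for a general $a\in A^n$. In particular, this holds if
\begin{equation}\label{simplecondition}
\ell\leq\frac{(d+2)^n}{2^{n-1}n!},
\end{equation}
and we always have
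\begin{equation}\label{deltabound}
\delta(A)<\big(2^{n-1}n!\,\ell\big)^{1/n}-1.
\end{equation}
\end{thm}

\begin{proof}
It suffices to find one tuple of spanning degree at most $d$. Start from any $a\in A^n$ that generates $A$. Let $F_k$ be the span of the $a^\alpha$ with $|\alpha|\leq k$, and let $F_{-1}=0$. The graded algebra
\[
A_0=\bigoplus_{k\geq0}F_k/F_{k-1}
\]
has dimension $\ell$. It is generated by the classes $\xi_i\in F_1/F_0$ of the $a_i$, and these are nilpotent. So $A_0$ is a local algebra of the form $\OO/I$. By Theorem \ref{thmlocal}, there is a polynomial map $\varphi=(\varphi_1,\ldots,\varphi_n)$ such that the elements $\varphi(\xi)^\alpha$, $|\alpha|\leq d$, span $A_0$.

Choose a basis $e_1=1,e_2,\ldots,e_\ell$ of $A$ and integers $k_1=0,k_2,\ldots,k_\ell$ such that the $e_j$ with $k_j\leq k$ form a basis of $F_k$, for each $k$. Then
\[
a_ie_j=\sum_{l:\ k_l\leq k_j+1}c_{ijl}\,e_l
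\]
with constants $c_{ijl}$. For $t\neq0$, it follows that
\[
(ta_i)(t^{k_j}e_j)=\sum_{l:\ k_l\leq k_j+1}c_{ijl}\,t^{k_j+1-k_l}\,(t^{k_l}e_l).
\]
So the matrix $M_i(t)$ of multiplication by $ta_i$ in the basis $(t^{k_j}e_j)$ has entries that are polynomials in $t$. Moreover, $M_i(0)$ is the matrix of multiplication by $\xi_i$ in $A_0$, in the basis formed by the classes of the $e_j$.

Let $C(t)$ be the matrix whose columns are the first columns of the matrices
\[
\varphi\big(M_1(t),\ldots,M_n(t)\big)^\alpha,\qquad|\alpha|\leq d.
\]
For $t\neq0$, these columns are the coordinate vectors of the elements $\varphi(ta)^\alpha\in A$. For $t=0$, they are the coordinate vectors of the elements $\varphi(\xi)^\alpha\in A_0$. The polynomial matrix $C(t)$ has rank $\ell$ at $t=0$, and hence for all but finitely many $t$. For such a $t\neq0$, we have $\delta(\varphi(ta))\leq d$.

By Lemma \ref{lemcount}, (\ref{simplecondition}) implies $\ell<\nu_n(d+1)$. To obtain (\ref{deltabound}), put $x=(2^{n-1}n!\,\ell)^{1/n}\geq2$ and take $d=\lceil x\rceil-2$.
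\end{proof}

\subsection{Extremal Algebras}

Let $W_D\subset\OO$ be the ideal generated by the monomials of weight greater than $D$. Its colength is $\nu_n(D)$.

\begin{thm}\label{thmsharp}
For $D\geq2$, we have $\delta(\OO/W_D)=D$. Hence, for every $d\geq1$, the conclusion of Theorem \ref{thmfinite} fails for some algebra of dimension $\nu_n(d+1)$.
\end{thm}

\begin{proof}
Let $a$ generate $\OO/W_D$. An invertible affine transformation of the tuple $a$ does not change $\delta(a)$. Since $W_D\subset\mm^2$, we may therefore assume that $a_i$ is the class of $X_i+b_i$, with $b_i\in\mm^2$.

Every monomial in $\mm^2$ has weight at least $2$. So the automorphism $\sigma:X_i\mapsto X_i+b_i$ does not lower weights, and $\sigma(W_D)\subset W_D$. The two ideals have the same colength, so they are equal. It follows that $\delta(a)\leq d$ if and only if $\Pol_d+W_D=\OO$. The largest degree of a monomial outside $W_D$ is $D$, attained by $X_1^D$. Hence $\delta(a)=D$.
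\end{proof}

\begin{example}
Let $A=\OO/\mm^k\times\OO/\mm^k$, with $k\geq2$. Separating the even and odd values of $\alpha_1$ in (\ref{nudef}) gives
\[
\dim A=2\binom{k+n-1}{n}=\nu_n(2k-1).
\]
Theorem \ref{thmfinite} yields $\delta(A)\leq2k-1$. This is exact, because in any embedding the line through the two points meets the scheme in length $2k$.
\end{example}

\begin{example}
Let $n=3$ and $I=(X_3)+(X_1,X_2)^{1000}$, so that $\ell=500500$. In the given coordinates, polynomials of degree $999$ are needed to span $\OO/I$, and no linear change of coordinates helps. Since $24\ell\leq230^3$, degree $228$ is enough after a general nonlinear change.
\end{example}

\section{Polynomial Models}\label{secmodels}

We now apply Theorem \ref{thmfinite} to algebras that determine a singularity.

\subsection{Multiple Zeros of Polynomial Systems}

\begin{thm}\label{thmsystem}
Let $f=(f_1,\ldots,f_n)^T\in\OO^n$ have an isolated zero of multiplicity $\mu\geq1$ at the origin. Then there are a polynomial system $g=(g_1,\ldots,g_n)^T$ with
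\[
\deg g_i<\big(2^{n-1}n!\,(\mu+n)\big)^{1/n}-1,
\]
a biholomorphic germ $\psi:(\CC^n,0)\to(\CC^n,p)$ and an invertible matrix $M$ over $\OO$ such that $g\circ\psi=Mf$. In particular, $g$ has an isolated zero at $p$ with the same local algebra as $f$.
\end{thm}

\begin{proof}
Let $Q=(f_1,\ldots,f_n)$. The ideal $\mm Q$ lies in $\mm^2$ and has colength at most $\mu+n$. By (\ref{deltabound}) and Lemma \ref{lemlift}, there are $\psi$ and polynomials $g_i$ of the stated degree with $g_i\circ\psi-f_i\in\mm Q$. This means that $g\circ\psi=Mf$, where $M$ is congruent to the identity matrix modulo $\mm$.
\end{proof}

By B\'ezout's theorem, any such system contains a polynomial of degree at least $\mu^{1/n}$.

\begin{example}
For a zero of corank one, the local algebra is $\CC[T]/(T^\mu)$ and a good tuple can be written down. Let $\mu=k^n$ with $k\geq2$, and take $a=(T,T^k,\ldots,T^{k^{n-1}})$. Expansion of exponents in base $k$ shows that $\delta(a)\leq n(k-1)$. The relations among the $a_i$ are generated by the familiar system
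\[
X_2-X_1^k,\quad\ldots,\quad X_n-X_{n-1}^k,\quad X_n^k,
\]
of degree $\mu^{1/n}$ (see \cite[Example 1]{Kol99}). Theorem \ref{thmsystem} says that every local structure of an isolated zero can be produced in this degree, up to a factor $O(n)$.
\end{example}

\subsection{Critical Points}

From now on, $f_1,\ldots,f_r\in\OO$ are germs with an isolated critical point at the origin, and $\mu_1,\ldots,\mu_r$ are their Milnor numbers. We put
\begin{equation}\label{dataA}
I_j=\mm J_{f_j}^2,\qquad A=\prod_{j=1}^r\OO/I_j,\qquad\Lambda=(n+1)\sum_{j=1}^r\left(\mu_j+\frac n2\right).
\end{equation}
Then $I_j\subset\mm^2$, and $\dim A\leq\Lambda$ by (\ref{colength}).

\begin{thm}\label{thmcritical}
If $\Lambda<\nu_n(d+1)$, then there are a polynomial $P\in\Pol_d$, distinct points $p_1,\ldots,p_r\in\CC^n$ and biholomorphic germs $\theta_j:(\CC^n,0)\to(\CC^n,p_j)$ such that
\[
P\circ\theta_j=f_j,\qquad j=1,\ldots,r.
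\]
In particular, every germ with an isolated critical point of Milnor number $\mu$ is right equivalent to a polynomial of degree less than
\[
\left(2^{n-1}(n+1)!\left(\mu+\frac n2\right)\right)^{1/n}-1.
\]
\end{thm}

\begin{proof}
By Theorem \ref{thmfinite} and Lemma \ref{lemlift}, there are distinct points $p_j$, biholomorphic germs $\psi_j$ and a polynomial $P\in\Pol_d$ with $P\circ\psi_j-f_j\in I_j$ for all $j$. By Lemma \ref{lemtougeron}, $P\circ\psi_j=f_j\circ\chi_j$ for some biholomorphic germ $\chi_j$. Take $\theta_j=\psi_j\circ\chi_j^{-1}$.

For $r=1$, take $d=\delta(A)$ in this argument and use (\ref{deltabound}). A translation moves $p_1$ to the origin without changing the degree of $P$.
\end{proof}

\begin{example}
Let $n=3$ and $\mu=10^6$. The bounds (\ref{classical}) give $101\leq d(f)\leq1000001$. Since $24\Lambda=96000144\leq458^3$, Theorem \ref{thmcritical} gives $d(f)\leq456$.
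\end{example}

The degeneration in Section \ref{secspan} is used only to show that a determinant is not identically zero. The polynomial $P$ itself can be found by linear algebra.

\begin{algorithm}[ht]
\caption{Polynomial Model of a Critical Point}\label{algmodel}
\begin{algorithmic}[1]
\REQUIRE a basis of $A=\OO/\mm J_f^2$, its multiplication table, and the class of $f$ in $A$;
\ENSURE a polynomial $P$ and a point $p$ at which $P$ is right equivalent to $f$;
\STATE $\ell\leftarrow\dim A$, \quad $d\leftarrow$ the least integer with $\ell<\nu_n(d+1)$;
\REPEAT
\STATE choose the $n\ell$ coordinates of $a\in A^n$ independently and uniformly in $\{1,\ldots,2\ell d\}$;
\UNTIL{the $a^\alpha$, $|\alpha|\leq d$, span $A$;}
\STATE solve $\sum_{|\alpha|\leq d}c_\alpha a^\alpha=f$ in $A$;
\STATE $P\leftarrow\sum_{|\alpha|\leq d}c_\alpha X^\alpha$, \quad $p\leftarrow a\bmod\mm$.
\end{algorithmic}
\end{algorithm}

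By Theorem \ref{thmfinite}, some $\ell\times\ell$ minor of the matrix of the $a^\alpha$ is a nonzero polynomial in the coordinates of $a$. Its degree is at most $\ell d$. By the Schwartz--Zippel lemma \cite{Sch80}, each trial in Algorithm \ref{algmodel} succeeds with probability at least $1/2$.

\begin{remark}
Theorems \ref{thmsystem} and \ref{thmcritical} hold over $\mathbb R$, with multiplicities computed over $\CC$. For real germs, the algebra $A$ is defined over $\mathbb R$, and its real tuples are Zariski dense in $A^n$. So $a$ and the polynomials can be chosen real. The proof of Lemma \ref{lemtougeron} then produces a real change of coordinates.
\end{remark}

\subsection{Hypersurfaces with Prescribed Singularities}

We keep the notation (\ref{dataA}) and assume in addition that $f_j(0)=0$. We must now also exclude unwanted singular points. This can be done on any smooth projective variety $S$. A line bundle $L$ on $S$ \emph{separates $k$-jets} at a point $q_0$ if every $k$-jet of a local section at $q_0$ is the jet of a global section.

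\begin{thm}\label{thmvariety}
Let $S$ be a smooth complex projective variety of dimension $n\geq2$. Let $H$ be a very ample line bundle, and let $L$ be a globally generated line bundle that separates $k$-jets at some point. If
\[
\Lambda<\nu_n(k+1),
\]
then there is a divisor $V\in|L\otimes H|$ with the following properties.
\begin{enumerate}[(1)]
\item $V$ has exactly $r$ singular points $p_1,\ldots,p_r$, and $(V,p_j)$ has the analytic type of $\{f_j=0\}$.
\item $V$ is reduced, and it is irreducible if $n\geq3$.
\item If $g_j$ is a local equation of $V$ at $p_j$, then the evaluation map
\[
H^0(S,L\otimes H)\longrightarrow\bigoplus_{j=1}^r\OO_{S,p_j}\big/\big((g_j)+J_{g_j}\big),
\]
defined by local trivializations, is surjective.
\end{enumerate}
\end{thm}

\begin{proof}
\emph{Step 1: placing the scheme.} Choose holomorphic coordinates $X$ and a trivialization of $L$ near a point where $L$ separates $k$-jets, with that point as the origin. For each $|\alpha|\leq k$, choose a section $s_\alpha$ of $L$ with
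\[
s_\alpha-X^\alpha\in\mm^{k+1}.
\]
By Theorem \ref{thmfinite}, there is $a\in A^n$ with $\delta(a)\leq k$. Let $\psi_j$ be as in Lemma \ref{lemlift}. For small $t\neq0$, the germs $t\psi_j$ take their values in the coordinate chart, and we can define
\[
E_t:H^0(S,L)\to A,\qquad E_t(s)=\big(s\circ(t\psi_j)\bmod I_j\big)_{j=1}^r.
\]
As $t\to0$, we have $t^{-|\alpha|}E_t(s_\alpha)\to a^\alpha$ in the finite-dimensional space $A$. The $a^\alpha$ span $A$, so $E_t$ is surjective for small $t\neq0$.

Fix such a $t$ and put $p_j=t\psi_j(0)$. Let $Z\subset S$ be the finite subscheme, supported at the distinct points $p_j$, whose ideal at $p_j$ corresponds to $I_j$ under $t\psi_j$. Then $H^0(S,L)\to H^0(Z,L|_Z)$ is surjective.

\emph{Step 2: prescribing the singularities.} Choose a section of $H$ that vanishes at none of the $p_j$, and use it to trivialize $H$ near these points. Multiplication by this section shows that the restriction of sections of $L\otimes H$ to $Z$ is surjective as well. So there is a section $s_0$ of $L\otimes H$ with
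\[
s_0\circ(t\psi_j)-f_j\in I_j,\qquad j=1,\ldots,r.
\]
Let $K$ be the space of sections of $L\otimes H$ that vanish on the scheme $Z$. By Lemma \ref{lemtougeron}, every section in $s_0+K$ defines a singularity of the required type at each $p_j$. The same lemma shows that its Jacobian ideal at $p_j$ corresponds to $J_{f_j}$, which contains $I_j$. Hence (3) holds for every such section.

\emph{Step 3: excluding other singular points.} Let $q\in S$ be different from all the $p_j$. Choose a section $s$ of $L$ and a section $h'$ of $H$ that do not vanish at $q$. Since $H$ is very ample, it has a section $h$ that vanishes at $q$ and at none of the $p_j$. This section is invertible on $Z$. By Step 1, there is a section $s'$ of $L$ with $hs'=h's$ on $Z$. Then $h's-hs'$ belongs to $K$ and does not vanish at $q$.

The linear system spanned by $s_0$ and $K$ therefore has no base point outside $\{p_1,\ldots,p_r\}$. By Bertini's theorem, its general member is smooth outside this set. A general member has the form $cs_0+s''$ with $c\neq0$ and $s''\in K$, so after scaling it lies in $s_0+K$. Its divisor $V$ satisfies (1) and (3).

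A divisor of positive dimension with isolated singularities is reduced. If $n\geq3$, it is also normal by Serre's criterion. Since $V$ is ample, it is connected, and hence irreducible for $n\geq 3$. This proves (2).
\end{proof}

Property (3) says that the linear system induces a versal deformation of all the singular points together. On $\PP^n$ it is the condition known as $T$-smoothness \cite{GLS06}.

\begin{cor}\label{corprojective}
Let analytic types of isolated hypersurface singularities in $n\geq2$ variables be given, with Milnor numbers $\mu_1,\ldots,\mu_r$, and let $\mu=\mu_1+\cdots+\mu_r$. If $d\geq1$ and
\[
\mu\leq\frac{(d+1)^n}{2^{n-2}(n+2)!},
\]
then there is a hypersurface of degree $d$ in $\PP^n$ with exactly these singularities, which also has properties (2) and (3) of Theorem \ref{thmvariety}. In particular, there is one of degree
\[
d<\big(2^{n-2}(n+2)!\big)^{1/n}\mu^{1/n}<(n+5)\,\mu^{1/n}.
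\]
\end{cor}

\begin{proof}
Take $S=\PP^n$, $L=\OO_{\PP^n}(d-1)$, $H=\OO_{\PP^n}(1)$ and $k=d-1$. Since each $\mu_j\geq1$, Lemma \ref{lemcount} gives
\[
\Lambda\leq\frac{(n+1)(n+2)}{2}\,\mu\leq\frac{(d+1)^n}{2^{n-1}n!}<\nu_n(d).
\]
So Theorem \ref{thmvariety} applies. For the last assertion, put $x=(2^{n-2}(n+2)!\,\mu)^{1/n}>1$ and take $d=\lceil x\rceil-1<x$. By the inequality of arithmetic and geometric means,
\[
2^{n-2}(n+2)!=2^{n-1}\prod_{i=3}^{n+2}i\leq2^{n-1}\left(\frac{n+5}{2}\right)^n<(n+5)^n.\qedhere
\]
\end{proof}

The case $r=1$ answers the question in the introduction and gives the upper bound in (\ref{twosided}).

\subsection{A Lower Bound for the Constant}\label{seclower}

B\'ezout's theorem gives only $A^*(n)\geq1$. A count of moduli gives more. Let $\tau(f)=\dim\OO/((f)+J_f)$ be the Tjurina number.

\begin{lem}[\cite{Liu18}]\label{lemtjurina}
If $f\in\mm^2$ has an isolated critical point with Milnor number $\mu$, then $\tau(f)\geq\mu/n$.
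\end{lem}

\begin{proof}
By the Brian\c{c}on--Skoda theorem \cite{BS74}, $f^n\in J_f$. So the powers of $f$ define a filtration of $\OO/J_f$ with at most $n$ nonzero quotients. Each quotient is a cyclic module over $\OO/((f)+J_f)$, and has dimension at most $\tau(f)$.
\end{proof}

\begin{thm}\label{thmlower}
Let $k\geq2$ and $\mu=(k-1)^n$. There is an isolated hypersurface singularity with Milnor number $\mu$ such that every hypersurface in $\PP^n$ having a singular point of this analytic type has degree
\[
d\geq\big((n-1)!\,\mu\big)^{1/n}-\frac{n+1}{2}.
\]
\end{thm}

\begin{proof}
Put $N=\mu+k$ and $T=\mm/\mm^{N+1}$. Let $\Omega\subset\mm^k/\mm^{N+1}$ be the set of jets whose homogeneous part of degree $k$ has an isolated critical point. This set is open and nonempty, so
\[
\dim\Omega=\dim T-c+1,\qquad\text{where }c=\binom{k-1+n}{n}.
\]
Every germ $f$ whose jet lies in $\Omega$ has Milnor number $(k-1)^n=\mu$, because the initial forms of its partial derivatives have degree $k-1$ and no common zero except the origin.

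Let $G$ be the algebraic group of pairs $(u,\sigma)$, where $u$ is a unit and $\sigma$ is an automorphism of $\OO/\mm^{N+1}$. It acts on $T$ by $f\mapsto u\,\sigma(f)$ and preserves $\Omega$. The tangent space to the orbit of $f\in\Omega$ is the image of $(f)+\mm J_f$ in $T$. It is contained in the image of $(f)+J_f$. Since $\mm^{N+1}\subset J_f\subset\mm$, the latter image has codimension $\tau(f)-1$ in $T$. By Lemma \ref{lemtjurina}, every orbit in $\Omega$ has dimension at most
\[
\dim T-\frac{\mu}{n}+1.
\]

For each germ with jet in $\Omega$, consider the least degree of a hypersurface having a singular point of its analytic type. By Corollary \ref{corprojective}, these degrees are bounded. Let $d_0$ be the largest of them. Then $d_0\geq k$, since the singular points have multiplicity $k$. Let $\Omega'\subset\Omega$ consist of the jets in $\Omega$ of polynomials of degree at most $d_0$. These polynomials have no terms of degree less than $k$, so
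\[
\dim\Omega'\leq\binom{d_0+n}{n}-c.
\]
After the singular point is moved to the origin of an affine chart, the definition of $d_0$ shows that every orbit in $\Omega$ meets $\Omega'$. Hence $\dim\Omega$ is at most $\dim\Omega'$ plus the largest dimension of an orbit:
\[
\dim T-c+1\leq\binom{d_0+n}{n}-c+\dim T-\frac{\mu}{n}+1.
\]
Therefore
\[
\frac{\mu}{n}\leq\binom{d_0+n}{n}\leq\frac{1}{n!}\left(d_0+\frac{n+1}{2}\right)^n,
\]
where the second step is the inequality of arithmetic and geometric means. Any germ whose least degree equals $d_0$ has the required property.
\end{proof}

Letting $k\to\infty$ gives the lower bound in (\ref{twosided}).

\begin{remark}
The asymptotic factor $2$ between the two sides of (\ref{twosided}) comes from the weight $2$ in (\ref{nudef}). By Theorem \ref{thmsharp}, it cannot be removed by an interpolation theorem that depends only on the length of the scheme. We do not know whether it can be removed for the particular ideals $\mm J_f^2$.
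\end{remark}

\end{document}
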